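\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{coro}[lm]{Corollary}
\newtheorem{teo}[lm]{Theorem}
\theoremstyle{definition}
\newtheorem{oss}[lm]{Remark}
\newtheorem{defi}[lm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\title[The obstacle problem for H\"ormander operators]{Free boundary regularity\\ in the obstacle problem\\ for H\"ormander operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Caffarelli's dichotomy for the obstacle problem driven by an arbitrary H\"ormander operator $\sum X_i^2+X_0$. Near a point where the contact set has positive upper density, the free boundary is a $C^\infty$ non-characteristic hypersurface. No group structure and no bound on the step are required, and Kolmogorov operators are included. For operators without drift, we also prove that at the remaining points the blow-up is a unique quadratic form, which depends continuously on the point. The main tool is an iterated estimate for finite differences, which forces blow-ups to be Euclidean.
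\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}
Let $u\ge 0$ solve the classical obstacle problem
\[
\Delta u=1_{\{u>0\}}
\]
in an open subset of $\R^N$. A fundamental theorem of Caffarelli \cite{Ca77} splits the free boundary $\partial\{u>0\}$ in two parts. Near a point where the contact set $\{u=0\}$ has positive upper density, the free boundary is a $C^1$ hypersurface, hence a smooth one by \cite{KN}. At any other free boundary point $x_0$ one has
\begin{equation}\label{classic}
u(x_0+\xi)=\frac12\,\langle A(x_0)\,\xi,\xi\rangle+o(|\xi|^2),
\end{equation}
with a matrix $A(x_0)$ depending continuously on $x_0$, see \cite{Ca98}.

Our subject is the same question for the hypoelliptic operators of H\"ormander \cite{Ho},
\begin{equation}\label{operator}
\mathcal L=\sum_{i=1}^m X_i^2+\sum_{i=1}^m b_i\,X_i+X_0 .
\end{equation}
Two families of examples have motivated the study of this problem. The first consists of the sub-Laplacians of sub-Riemannian geometry. The second consists of Kolmogorov operators, for which the free boundary is the exercise boundary of an American option of Asian type.

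The optimal intrinsic regularity of the \emph{solution} is known, see Danielli, Garofalo and Salsa \cite{DGS} for Carnot groups and Frentz, Nystr\"om, Pascucci and Polidoro \cite{FNPP} for Kolmogorov operators. Much less is known on the \emph{free boundary}. One reason is that the Euclidean theory rests on convexity and on monotonicity formulas, and these are not available here (see for instance \cite{FF}). The only results we are aware of are that of Danielli, Garofalo and Petrosyan \cite{DGP} for Carnot groups of step two, and that of Bowman \cite{Bow} for the model Kolmogorov operator. They are compared with ours in Subsection \ref{sec:comments}.

We prove the dichotomy, and the smoothness of the regular part, for every operator \eqref{operator}. We also prove the analogue of \eqref{classic} for every such operator with $X_0=0$.

\subsection{Some definitions}
The statements require three definitions.

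\begin{defi}[Operator and solutions]
Let $\Omega\subset\R^N$ be open, with $N\ge2$. Let $X_0,X_1,\dots,X_m$ be smooth real vector fields on $\Omega$, and let $b_1,\dots,b_m,f\in C^\infty(\Omega)$ with $f>0$. We give weight $1$ to $X_1,\dots,X_m$ and weight $2$ to $X_0$. The weight of an iterated commutator is the sum of the weights of its entries. We assume that, for some integer $\kappa\ge2$, the fields and their commutators of weight at most $\kappa$ span $\R^N$ at every point. As our results are local, this is just H\"ormander's condition.

A \emph{solution} is a function $u\in C(\Omega)$ such that
\begin{equation}\label{problem}
u\ge0,\qquad \mathcal Lu=f\,1_{\{u>0\}}\quad\mbox{in the sense of distributions.}
\end{equation}
Its \emph{free boundary} is $\F=\Omega\cap\partial\{u>0\}$.
\end{defi}

This is the usual normal form of the problem with a smooth obstacle $\varphi$ such that $\mathcal L\varphi<0$: one subtracts the obstacle and sets $f=-\mathcal L\varphi$.

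\begin{defi}[Model group]
Let $\mathfrak g$ be the free Lie algebra on generators $Y_1,\dots,Y_m$ of weight $1$ and $Y_0$ of weight $2$, modulo the commutators of weight larger than $\kappa$. We fix a basis $Z_1,\dots,Z_n$ made of iterated commutators, starting with the generators. The simply connected group $\G$ with Lie algebra $\mathfrak g$ is identified with $\mathfrak g=\R^n$ by exponential coordinates. We write
\[
g=(y,t,z),\qquad \pi(g)=(y,t),
\]
where $y\in\R^m$ corresponds to $Y_1,\dots,Y_m$, the variable $t\in\R$ to $Y_0$, and $z$ to $[\mathfrak g,\mathfrak g]$. The dilation $D_r$ multiplies each coordinate of weight $j$ by $r^j$. We denote by $B_1$ the Euclidean unit ball of $\R^n$, and set
\[
B_r=D_r(B_1),\qquad B_1^+=B_1\cap\{t>0\},\qquad y_e=\langle y,e\rangle\quad\mbox{for }e\in\R^m.
\]
If $X_0\equiv0$ we say that there is \emph{no drift}. In this case $Y_0$ and $t$ are omitted and every condition on $t$ is void, so that $B_1^+=B_1$.
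\end{defi}

\begin{defi}[Blow-ups and density]
Let $Z_j(X)$ be obtained from $Z_j$ by replacing each $Y_i$ with $X_i$. For $x\in\Omega$ we set
\[
\Phi_x(g)=\exp\Big(\sum_{j=1}^n g_j\,Z_j(X)\Big)(x),\qquad
u_{x,r}(g)=\frac{u(\Phi_x(D_r g))}{f(x)\,r^2}.
\]
A \emph{blow-up} at $x\in\F$ is a locally uniform limit on $\G$ of $u_{x,r_j}$, for some $r_j\to0$. The \emph{density of the contact set} at scale $r$ is
\[
\theta(x,r)=\frac{|\{u_{x,r}=0\}\cap B_1^+|}{|B_1^+|}.
\]
\end{defi}

For a forward parabolic operator, $X_0$ points to the past. Thus $\theta$ is measured backward in time, as is customary.

\subsection{Main results}
Recall that a hypersurface is \emph{non-characteristic} if, at each of its points, at least one of $X_1,\dots,X_m$ is transversal to it.

\begin{teo}[Free boundary regularity]\label{teo:main}
Let $u$ solve \eqref{problem} and let $x_0\in\F$. Every sequence $r_j\to0$ has a subsequence which produces a blow-up at $x_0$. Moreover:
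\begin{itemize}
\item[{\it i)}] if $\boxed{\limsup_{r\to0}\theta(x_0,r)>0}$ (regular point), there is a unit vector $e\in\R^m$ such that
\[
u_{x_0,r}\to\frac12\,(y_e)_+^2\qquad\mbox{as }r\to0.
\]
In a neighborhood of $x_0$, the set $\F$ is a non-characteristic $C^\infty$ hypersurface made of regular points, with $u>0$ on one side and $u=0$ on the other;
\item[{\it ii)}] if $\boxed{\lim_{r\to0}\theta(x_0,r)=0}$ (singular point), every blow-up at $x_0$ satisfies
\begin{equation}\label{poly}
v(y,t,z)=\frac12\,\langle A\,y,y\rangle+(1-\tr A)\,t\qquad\mbox{for }t\ge0,
\end{equation}
for some symmetric matrix $A\ge0$ with $\tr A\le1$. If there is no drift, then $\tr A=1$.
\end{itemize}
\end{teo}

We denote by $\Sigma$ the set of singular points, which is relatively closed in $\Omega$. We write $\mathcal M$ for the set of symmetric $m\times m$ matrices $A\ge0$ with $\tr A=1$, and $P_A=\frac12\langle A\,y,y\rangle$.

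\begin{teo}[Singular points]\label{teo:sing}
Assume that there is no drift. Then there is a continuous map $A:\Sigma\to\mathcal M$ such that, for every compact set $\K\subset\Omega$,
\begin{equation}\label{unique}
\lim_{r\to0}\ \sup_{x\in\Sigma\cap\K}\|u_{x,r}-P_{A(x)}\|_{L^\infty(B_1)}=0.
\end{equation}
Moreover, for some $r_1>0$,
\begin{equation}\label{dini}
\sup_{x\in\Sigma\cap\K}\int_0^{r_1}\theta(x,r)\,\frac{dr}{r}<+\infty.
\end{equation}
\end{teo}

Let us spell out these results in the two model cases.

\begin{coro}[Carnot groups]\label{coro:carnot}
Let $X_1,\dots,X_m$ be a basis of the first layer of a Carnot group $\mathbb H$ of any step, with Carnot--Carath\'eodory distance $d_c$. Let $u$ solve \eqref{problem} with $\mathcal L=\sum X_i^2$, and let $x_0\in\F$.
\begin{itemize}
\item[{\it i)}] If $\{u=0\}$ has positive upper density at $x_0$ with respect to $d_c$-balls, then $\F$ is a non-characteristic $C^\infty$ hypersurface near $x_0$.
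\item[{\it ii)}] Otherwise, denoting by $h'$ the first layer component of $h\in\mathbb H$,
\[
u(x_0\,h)=\frac{f(x_0)}2\,\langle A(x_0)\,h',h'\rangle+o\big(d_c(0,h)^2\big).
\]
If $k\ge1$ is the rank of $A(x_0)$, then near $x_0$ the set $\Sigma$ lies in the zero set of a continuous $\R^k$-valued map whose horizontal differential is continuous and surjective.
\end{itemize}
\end{coro}
\begin{proof}
Here $\Phi_x(g)=x\,\Pi(g)$, where $\Pi:\G\to\mathbb H$ is the homomorphism sending $Y_i$ to $X_i$. In exponential coordinates $\Pi$ is a linear surjection commuting with dilations. Hence the two notions of positive upper density agree, and the theorems give {\it i)} and the expansion in {\it ii)}.

By \eqref{unique} and $A^2\le A$, we have $A(x)(x^{-1}\xi)'=o(d_c(x,\xi))$, uniformly for $x,\xi\in\Sigma\cap\K$. Together with the continuity of $A$, this is the hypothesis of Whitney's extension theorem on Carnot groups \cite{VP}. It provides a continuous map $\mathbb H\to\R^m$ which vanishes on $\Sigma\cap\K$, and whose horizontal differential is continuous and equals $A$ there. It is left to select $k$ of its components.
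\end{proof}

\begin{coro}[Kolmogorov operator]
In the variables $(s,q,v)\in\R\times\R^m\times\R^m$, let $u\ge0$ be a continuous solution of
\[
\Delta_v u-\langle v,\nabla_q u\rangle-\partial_s u=f\,1_{\{u>0\}}.
\]
Suppose that at $(s_0,q_0,v_0)\in\F$ the contact set has positive upper density with respect to the cylinders
\[
\big\{s_0-r^2<s<s_0,\ |q-q_0-(s-s_0)\,v_0|<r^3,\ |v-v_0|<r\big\}.
\]
Then, near this point, $\F$ is the graph of a $C^\infty$ function expressing one component of $v$ in terms of all the other variables.
\end{coro}
\begin{proof}
Take $X_i=\partial_{v_i}$ and $X_0=-\partial_s-\langle v,\nabla_q\rangle$. These fields are left-invariant and homogeneous on the Galilean group. The densities are compared as in the previous proof, and Theorem \ref{teo:main} {\it i)} applies.
\end{proof}

\subsection{Comments}\label{sec:comments}
\begin{itemize}
\item ({\it The method}) We use the scheme devised by Brasco and Lindgren \cite{BL} for the fractional $p$-Laplacian. One subtracts the equation from its translate and obtains a Caccioppoli-type inequality for the difference. This inequality is read as a bound on \emph{second} differences, with a fractional gain. Second differences control first ones, and the process is repeated finitely many times.

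In our case the inequality is of $L^1$ type, which allows for the drift, and the fractional gain comes from hypoellipticity. The outcome is a bound for one full derivative in every direction of $\G$, however large its weight. By scaling, an entire solution with quadratic growth cannot depend on variables of weight at least $3$. The commutators of weight $2$ are then removed by using $u\ge0$. Thus all blow-ups solve the Euclidean problem (Theorem \ref{teo:liouville}).

The scheme is used twice more. It gives boundary estimates for the linearized problem. At singular points, it shows that the errors caused by the variables $z$ are summable over dyadic scales.

\item ({\it Previous results}) In \cite{DGP} the free boundary is shown to be $C^{1,\alpha}$ under a thickness assumption, for the sub-Laplacian of a Carnot group of step two. The use of right-invariant derivatives, and the idea that entire solutions should not depend on the vertical variables, come from that paper. For the Kolmogorov operator, \cite{Bow} proves that solutions are Lipschitz in all variables. It also proves that, under a thickness assumption, the free boundary is a graph which is Lipschitz in velocity and $1/2$-H\"older in time and position. To the best of our knowledge, there was no result on the regularity of the free boundary in higher step or for general vector fields, and Theorem \ref{teo:sing} is new already in the first Heisenberg group.

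\item ({\it Other borrowed ideas}) Fractional differences along commutators go back to \cite{Ho}, and were iterated for nonlinear equations in the Heisenberg group in \cite{Cap,Do}. The $L^1$ estimate for differences is in the spirit of \cite{BK}. The proof of quadratic growth follows \cite{CKS,FNPP}. Proposition \ref{prop:half} is a form of the boundary regularity of \cite{KoN,De}. Section \ref{sec:main} is an improvement of flatness by compactness; see \cite{DS} for higher order approximation at a free boundary and \cite{SY} for obstacle problems without monotonicity formulas. In Section \ref{sec:sing} we follow the quadratic part of $u$ along the scales, as in \cite{ALS}, and obtain a discrete substitute for Monneau's formula \cite{Mo}.

\item ({\it What is left open}) In the presence of a drift, we do not prove that the blow-up at a singular point is unique. The convergence in \eqref{unique} comes with no rate.
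\end{itemize}

\subsection{Plan of the paper}
Section \ref{sec:prelim} collects the linear theory and the Euclidean classification. Section \ref{sec:basic} contains the finite difference scheme and its first two consequences. Theorems \ref{teo:main} and \ref{teo:sing} are proved in Sections \ref{sec:main} and \ref{sec:sing}. Two appendices contain a uniform interior estimate and two barrier arguments.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We fix a solution $u$ and a compact set $\K\subset\Omega$. Constants may depend on them, on the data, and on the radii and orders of differentiation appearing in a statement. They never depend on the point $x\in\K$ or on the scale $r$.

We write $|g|$ for the Euclidean norm and $\|g\|=\inf\{R:g\in B_R\}$, so that
\[
|g|\le\|g\|\le|g|^{1/\kappa}\qquad\mbox{in }B_1.
\]
We have $|B_R|=R^Q|B_1|$, where $Q\ge3$ because $N\ge2$ and $\kappa\ge 2$.

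Degrees of polynomials are counted with weights. We denote by $\mathcal P_d$ the space of polynomials of degree at most $d$, with the norm of $L^\infty(B_1)$, and by $\mathrm T_dF\in\mathcal P_d$ the weighted Taylor polynomial of $F$ at $0$. The ordinary Taylor formula gives
\begin{equation}\label{taylor}
\|(F-\mathrm T_{d-1}F)\circ D_\rho\|_{C^k(B_1)}\le C\,\rho^d\,\|F\|_{C^k(B_\rho)},\qquad k\ge d,\quad 0<\rho\le1.
\end{equation}
The same holds if all the balls are intersected with $\{y_e>0\}$.

The $Y_i$ are regarded as left-invariant vector fields. Finite differences are taken on the left: for $h\in\G$ and $Z\in\mathfrak g$,
\[
\delta_hw(g)=w(h\,g)-w(g),\qquad \widehat Zw=\lim_{\tau\to0}\frac{\delta_{\tau Z}w}{\tau}.
\]
The field $\widehat Z$ is right-invariant and divergence free, and it commutes with the $Y_i$. If $Z$ has weight $j$, then $\widehat Z(w\circ D_R)=R^j(\widehat Zw)\circ D_R$.

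\subsection{The model operator}
We set
\[
L=\sum_{i=1}^mY_i^2+Y_0,\qquad\mbox{so that}\quad L(V\circ\pi)=(\Delta_yV+\partial_tV)\circ\pi.
\]
By \cite[Section 2]{Fo}, there is $\Gamma\in C^\infty(\G\setminus\{0\})$, homogeneous of degree $2-Q$, such that
\begin{equation}\label{folland}
L(F*\Gamma)=(LF)*\Gamma=-F,\qquad\mbox{where } F*\Gamma(g)=\int F(k)\,\Gamma(k^{-1}g)\,dk,
\end{equation}
for every compactly supported distribution $F$. By the weak maximum principle, $\Gamma$ is unique and nonnegative. By Bony's maximum principle \cite{Bo}, the zeros of $\Gamma$ propagate in $\G\setminus\{0\}$ along the integral curves of $\pm Y_1,\dots,\pm Y_m$. Hence so does its positivity.

If $\varphi_\eps$ is a Euclidean mollifier, the regularization
\begin{equation}\label{moll}
w_\eps(g)=\int\varphi_\eps(h)\,w(h\,g)\,dh
\end{equation}
commutes with $L$. For a smooth convex $\beta$ we have $L\beta(w_\eps)\ge\beta'(w_\eps)\,Lw_\eps$. Passing to the limit we get Kato's inequality: for locally bounded $w$ and $F$,
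\begin{equation}\label{kato}
Lw\ge F\qquad\Longrightarrow\qquad Lw_+\ge F\,1_{\{w>0\}}.
\end{equation}

\begin{defi}[Model solutions]
A \emph{model solution} in an open subset of $\G$ is a continuous function $v\ge0$ such that $0\le Lv\le1$, and $Lv=1$ in $\{v>0\}$.
\end{defi}

This class is preserved by left translations, by the scalings $v\mapsto R^{-2}v\circ D_R$, and by locally uniform limits.

\subsection{The rescaled operators}
We use the lifting and approximation theorems of Rothschild and Stein \cite{RS}; see \cite[Sections 1--2]{BBP} for a full proof with a field of weight $2$. Composing the canonical coordinates of the lifted fields with the projection on $\Omega$, they take the following form.

\begin{prop}[Rothschild--Stein]
There is $r_0>0$ with the following property. For every $x\in\K$, the map $\Phi_x$ is a submersion near $\overline B_{r_0}$, and there are smooth vector fields $Y_i^x$ near $\overline B_{r_0}$ such that
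\[
Y_i^x(\varphi\circ\Phi_x)=(X_i\varphi)\circ\Phi_x\qquad\mbox{for every smooth }\varphi.
\]
If $j$ is the weight of $Y_i$, then for all $k$ and $R$
\[
\|r^j\,D_r^*Y_i^x-Y_i\|_{C^k(B_R)}\le C\,r,\qquad 0<r\le r_0/R.
\]
\end{prop}

Distributions can be pulled back by submersions. Therefore
\begin{equation}\label{rescaled}
L_{x,r}\,u_{x,r}=f_{x,r}\,1_{\{u_{x,r}>0\}}\quad\mbox{in }B_{r_0/r},\qquad
L_{x,r}=\sum_{i=1}^m\widetilde Y_i^2+\widetilde Y_0,
\end{equation}
where $\widetilde Y_i-Y_i$ and $f_{x,r}-1$ are $O(r)$ in every space $C^k(B_R)$. The terms containing the $b_i$ have been absorbed in $\widetilde Y_0$. We set $L_{x,0}=L$. Observe that $u_{x,\rho r}=\rho^{-2}u_{x,r}\circ D_\rho$. Since $\Phi_x$ is open, $x\in\F$ implies $0\in\partial\{u_{x,r}>0\}$.

The next result is proved in Appendix \ref{sec:A}.

\begin{prop}[Uniform linear estimates]\label{prop:linear}
Let $\mathcal O\subset B_R$ be open, and let $\widetilde L=L_{x,r}$ with $r\ge0$ small in terms of $R$. Suppose that $w,\widetilde Lw\in L^\infty(\mathcal O)$. Then:
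\begin{itemize}
\item[{\it i)}] there is $\alpha>0$, independent of $w,x,r$, such that for every $\mathcal O'\Subset\mathcal O$
\[
\|w\|_{C^{0,\alpha}(\mathcal O')}\le C\,\big(\|w\|_{L^\infty(\mathcal O)}+\|\widetilde Lw\|_{L^\infty(\mathcal O)}\big);
\]
\item[{\it ii)}] if $w\in C(\overline{\mathcal O})$ and $\widetilde Lw\ge0$, then $w\le\max_{\partial\mathcal O}w$.
\end{itemize}
\end{prop}

\begin{lm}[Growth and compactness]\label{lm:growth}
For $x\in\F\cap\K$ we have $u_{x,r}(g)\le C\|g\|^2$ in $B_{r_0/r}$. If $x_j\in\F\cap\K$ and $r_j\to0$, a subsequence of $u_{x_j,r_j}$ converges locally uniformly to a model solution $v$ in $\G$, with $v\le C\|g\|^2$ and $0\in\partial\{v>0\}$.
\end{lm}
\begin{proof}
We must bound $S(x,r)=\sup_{B_1}u_{x,r}$ for $r\le r_0$. If this fails, we can find $x_j$ and $r_j\to0$ such that $S_j=S(x_j,r_j)\to\infty$ and $S(x_j,r)\le S_j$ for $r_j\le r\le r_0$. Then
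\[
u_{x_j,r_j}/S_j\le R^2\quad\mbox{in }B_R,\qquad 1\le R\le r_0/r_j.
\]
By Proposition \ref{prop:linear}, a subsequence converges to some $w\ge0$ with quadratic growth, such that $Lw=0$, $w(0)=0$ and $\sup_{B_1}w=1$.

The interior derivative estimates for $L$, rescaled to $B_R$ with $R\to\infty$, give $w\in\mathcal P_2$. As $w$ has a zero minimum at $0$, it is a nonnegative quadratic form in $y$. Its trace vanishes because $Lw=0$. Thus $w=0$, a contradiction.

The second assertion follows from Proposition \ref{prop:linear}, equation \eqref{rescaled} and the nondegeneracy Lemma \ref{lm:nondeg}.
\end{proof}

\subsection{Entire Euclidean solutions}
The following alternative is a known consequence of \cite{We,CPS}. Time is reversed with respect to those papers.

\begin{prop}\label{prop:euclid}
Let $V\ge0$ be a continuous solution of $\Delta V+\partial_tV=1_{\{V>0\}}$ in $\R^{m+1}$, with $V\le C(|y|^2+|t|)$ and $0\in\partial\{V>0\}$. Set $V_\rho(y,t)=\rho^{-2}V(\rho y,\rho^2t)$. Then either $V$ has the form \eqref{poly}, or $V_{\rho_j}\to\frac12(y_e)_+^2$ locally uniformly, for some $\rho_j\to0$ and some unit vector $e$.
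\end{prop}
\begin{proof}
We use two facts from \cite{We} and \cite[Sections 5--6]{CPS}. First, the Weiss energy $\mathcal W(V_\rho)$ is nondecreasing in $\rho$, and it is constant exactly when $V$ is $2$-homogeneous in $\{t\ge0\}$. In particular, limits of $V_\rho$ as $\rho\to0$ or $\rho\to\infty$ are homogeneous there. Second, the nonnegative homogeneous solutions in $\{t\ge0\}$ with quadratic growth are $0$, the functions $\frac12(y_e)_+^2$ with $|e|=1$, and the polynomials \eqref{poly}. Their energies are $0$, $w_0$ and $2w_0$ respectively, with $w_0>0$.

Let $V_0$ be a limit of $V_\rho$ as $\rho\to0$. By nondegeneracy, $V_0\not\equiv0$. Two solutions with quadratic growth which agree for $t\ge0$ agree everywhere, since the modulus of their difference is a subsolution of $\Delta+\partial_t$. Hence either $V_0=\frac12(y_e)_+^2$ in $\R^{m+1}$, or $V_0$ has the largest possible energy $2w_0$. In the latter case $\mathcal W(V_\rho)$ is constant, so that $V=V_0$ for $t\ge0$.
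\end{proof}

When there is no drift, we apply this to functions independent of $t$.

\section{Basic estimates}\label{sec:basic}

\subsection{An $L^1$ Caccioppoli inequality}
The next lemma provides the gain of differentiability which will be iterated.

\begin{lm}\label{lm:cacc}
Let $0<\rho<R$ and $\Lambda\ge0$. Let $w\in L^\infty(B_R)$ satisfy $Lw_+\ge-\Lambda$ and $Lw_-\ge-\Lambda$. Then $Lw$ is a Radon measure and
\begin{equation}\label{sup}
|Lw|(B_\rho)+\|w\|_{L^\infty(B_\rho)}\le C\,\big(\|w\|_{L^1(B_R)}+\Lambda\big).
\end{equation}
Moreover, for $|h|$ small in terms of $\rho$ and $R$,
\begin{equation}\label{gain}
\|\delta_hw\|_{L^1(B_\rho)}\le C\,|h|^{1/\kappa}\,\big(\|w\|_{L^1(B_R)}+\Lambda\big).
\end{equation}
\end{lm}
\begin{proof}
Treating $w_+$ and $w_-$ separately, we may assume $w\ge0$. Take $\eta\in C_0^\infty(B_R)$ with $0\le\eta\le1$ and $\eta=1$ near $\overline B_\rho$. Testing the nonnegative measure $Lw+\Lambda$ with $\eta$, we see that the total variation of $\eta\,Lw$ is at most $C(\|w\|_{L^1(B_R)}+\Lambda)$. By \eqref{folland},
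\[
\eta\,w=-(\eta\,Lw)*\Gamma-([L,\eta]\,w)*\Gamma.
\]
The distribution $[L,\eta]w$ is supported away from $\overline B_\rho$. So the last term is smooth near $\overline B_\rho$, with $C^1$ norm at most $C\|w\|_{L^1(B_R)}$. The first term on the right is at most $\Lambda\,\eta*\Gamma\le C\Lambda$. This proves \eqref{sup}.

For \eqref{gain}, it is now enough to check that
\begin{equation}\label{kernel}
\int_{B_\rho}|\Gamma(k^{-1}h\,g)-\Gamma(k^{-1}g)|\,dg\le C\,|h|^{1/\kappa},\qquad k\in B_R.
\end{equation}
Write $k^{-1}h\,g=h'\,k^{-1}g$ with $h'=k^{-1}h\,k$. Then $|h'|\le C|h|$, so $s=\|h'\|\le C|h|^{1/\kappa}$. By homogeneity,
\[
|\Gamma(h'g)-\Gamma(g)|\le C\,s\,\|g\|^{1-Q}\qquad\mbox{for }\|g\|\ge Cs,
\]
and $\|g\|^{1-Q}$ is locally integrable. The region $\|g\|\le Cs$ contributes at most $Cs^2$. This gives \eqref{kernel}.
\end{proof}

\subsection{The iteration}
We fix $\sigma=2/(2\kappa+1)$. Then $\sigma<1/\kappa$, and no integer multiple of $\sigma$ equals $1$.

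\begin{prop}[Finite difference scheme]\label{prop:scheme}
Let $Z\in\mathfrak g$ with $|Z|\le1$. Let $w\in C(B_R)$ satisfy $|w|\le\Lambda$ and, for every small $\tau>0$,
\[
L(\delta_{\tau Z}w)_\pm\ge-\Lambda\,\tau\qquad\mbox{wherever }\delta_{\tau Z}w\mbox{ is defined.}
\]
Then for every $\rho<R$, and $\tau$ small in terms of $\rho$ and $R$,
\begin{equation}\label{scheme}
\Big\|\frac{\delta_{\tau Z}w}{\tau}\Big\|_{L^\infty(B_\rho)}\le C\,\Lambda,\qquad
\Big\|\frac{\delta_{\tau Z}w}{\tau}-\widehat Zw\Big\|_{L^1(B_\rho)}\le C\,\Lambda\,\tau^\sigma.
\end{equation}
\end{prop}
\begin{proof}
Let $\gamma_i=\min\{1,i\sigma\}$. We prove by induction on $i$ that
\begin{equation}\label{first}
\|\delta_{\tau Z}w\|_{L^1(B_\rho)}\le C\,\Lambda\,\tau^{\gamma_i},\qquad\mbox{for every }\rho<R\mbox{ and small }\tau.
\end{equation}
This is clear for $i=0$. Assume it for some $i$, and apply \eqref{gain} to $\delta_{\tau Z}w$ with $h=\tau Z$, in the ball of radius $(\rho+R)/2$. We get
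\begin{equation}\label{second}
\|\delta^2_{\tau Z}w\|_{L^1(B_\rho)}\le C\,\Lambda\,\tau^{\gamma_i+\sigma},\qquad 0<\tau\le\tau_0.
\end{equation}
Since $\tau\mapsto\tau Z$ is a one-parameter subgroup,
\begin{equation}\label{marchaud}
\frac{\delta_{\tau Z}w}{\tau}-\frac{\delta_{2\tau Z}w}{2\tau}=-\frac{\delta^2_{\tau Z}w}{2\tau}.
\end{equation}
Let $J$ be such that $\tau_0/2<2^J\tau\le\tau_0$. Adding \eqref{marchaud} over the scales $\tau,2\tau,\dots,2^{J-1}\tau$ gives
\[
\Big\|\frac{\delta_{\tau Z}w}{\tau}\Big\|_{L^1(B_\rho)}\le C\Lambda+C\Lambda\sum_{j=0}^{J-1}(2^j\tau)^{\gamma_i+\sigma-1}\le C\,\Lambda\,\tau^{\gamma_{i+1}-1},
\]
because $\gamma_i+\sigma\ne1$. This proves \eqref{first}.

After $\kappa+1$ steps we have $\gamma_i=1$, and \eqref{sup} yields the first estimate in \eqref{scheme}. In particular $\widehat Zw$ is locally bounded, and it is the $L^1_{loc}$ limit of the difference quotients. The second estimate follows by using \eqref{second} with $\gamma_i=1$, and adding \eqref{marchaud} over the scales $\tau/2,\tau/4,\dots$
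\end{proof}

\begin{coro}[Derivatives of model solutions]\label{coro:der}
Let $v,v'$ be model solutions in $B_R$, bounded by $\Lambda$. Let $Z\in\mathfrak g$ and $\rho<R$. Then
\begin{equation}\label{der}
\|\widehat Zv\|_{L^\infty(B_\rho)}\le C\,\Lambda,\qquad L(\widehat Zv)_\pm\ge0.
\end{equation}
Moreover, with a constant depending also on $\Lambda$,
\begin{equation}\label{stable}
\|\widehat Zv-\widehat Zv'\|_{L^1(B_\rho)}\le C\,\|v-v'\|_{L^\infty(B_R)}^{\sigma/(1+\sigma)}.
\end{equation}
\end{coro}
\begin{proof}
On $\{\delta_hv>0\}$ the translate of $v$ is positive, so $L\delta_hv=1-Lv\ge0$ there. By \eqref{kato} we get $L(\delta_hv)_+\ge0$, and likewise $L(\delta_hv)_-\ge0$. Proposition \ref{prop:scheme} now gives \eqref{der}. It also bounds the left-hand side of \eqref{stable} by $C\Lambda\tau^\sigma+C\|v-v'\|_{L^\infty(B_R)}/\tau$, and we optimize in $\tau$.
\end{proof}

\subsection{Entire solutions}

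\begin{teo}[Entire solutions are Euclidean]\label{teo:liouville}
Let $v$ be a model solution in $\G$ with $v\le C(1+\|g\|)^2$. Then $v=V\circ\pi$, where $\Delta V+\partial_tV=1_{\{V>0\}}$.
\end{teo}
\begin{proof}
For $R\ge1$, the model solutions $v_R=R^{-2}v\circ D_R$ are locally equibounded. If $Z$ has weight $j$, then \eqref{der} applied to $v_R$ gives
\begin{equation}\label{decay}
\|\widehat Zv\|_{L^\infty(B_R)}\le C\,R^{2-j}.
\end{equation}

\noindent{\it Case $\boxed{j\ge3}$.} Here \eqref{decay} gives $\widehat Zv=0$. Thus $v$ is invariant under the normal subgroup $\G_3$ spanned by the elements of weight at least $3$.

\smallskip
\noindent{\it Case $\boxed{Z=[Y_a,Y_b],\ 1\le a,b\le m}$.} By \eqref{decay}, $M=\operatorname{ess\,sup}_\G\widehat Zv$ is finite. Suppose that $M>0$. Along a sequence $R\to\infty$, we have $v_R\to v_\infty$ locally uniformly. By \eqref{stable}, we may assume that
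\[
\widehat Zv_R=(\widehat Zv)\circ D_R\to\widehat Zv_\infty\qquad\mbox{a.e.}
\]
Consider the nonempty open set $\mathcal O=\{g\ne0:\Gamma(g^{-1})>0\}$. We claim that
\begin{equation}\label{claim}
\widehat Zv_\infty=M\qquad\mbox{a.e. in }\mathcal O.
\end{equation}

By \eqref{der}, the functions $p_R=M-(\widehat Zv_R)_+$ satisfy $p_R\ge0$ and $Lp_R\le0$. If \eqref{claim} fails, Egorov's theorem gives a compact set $E\subset\mathcal O$ with $|E|>0$ and a number $\eps>0$, such that $p_R\ge\eps$ on $E$ for all large $R$ in the sequence. The potential $G=1_E*\Gamma$ is bounded and tends to $0$ at infinity. It is also continuous and positive near $0$. Fix $c>0$ with $c\,G<\eps$, and set $q=c\,G-p_R$. Then
\[
Lq\ge-c\,1_E,\qquad q<0\ \mbox{ on }E,
\]
so $Lq_+\ge0$ by \eqref{kato}. The rescaled form of \eqref{sup} bounds $\|q_+\|_{L^\infty(B_\rho)}$ by a constant times the mean of $q_+$ on $B_{2\rho}$. This mean tends to $0$ as $\rho\to\infty$, since $q_+\le c\,G$. Hence $p_R\ge c\,G$.

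It follows that $p_R\ge c'$ in $B_s$, for some $c',s>0$ independent of $R$. In other words, $\widehat Zv\le M-c'$ in $B_{sR}$. For $R\to\infty$ this contradicts the definition of $M$, and \eqref{claim} is proved.

Now take $k$ with $\Gamma(k)>0$ and $\pi(k)\ne0$. Following $Y_a,Y_b,-Y_a,-Y_b$ in turn, each for a time $s$, amounts to a right multiplication by an element of $(s^2Z)\,\G_3$. Starting from $k$, we repeat this path, or its reverse, any number of times. If $s$ is small, the projection by $\pi$ stays close to $\pi(k)$, so the origin is never met. Thus $\Gamma$ stays positive. Taking inverses, we conclude that
\[
(\tau Z)\,k^{-1}\in\G_3\,\mathcal O\qquad\mbox{for every }\tau\in\R.
\]
By the $\G_3$-invariance of $v_\infty$, identity \eqref{claim} holds in the open set $\G_3\,\mathcal O$. So $\tau\mapsto v_\infty((\tau Z)k^{-1})$ is affine on $\R$, with slope $M$. This is impossible, since $v_\infty\ge0$. Therefore $\widehat Zv\le0$, and exchanging $a$ and $b$ gives $\widehat Zv=0$.

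\smallskip
The two cases show that $v$ is invariant under the commutator subgroup, that is $v=V\circ\pi$. The function $\Delta V+\partial_tV$ is bounded and equals $1$ in $\{V>0\}$. By the classical $L^p$ estimates, it vanishes a.e. on $\{V=0\}$.
\end{proof}

\subsection{The linearized problem}
The same scheme gives regularity up to a hyperplane $\{y_e=0\}$.

\begin{prop}[Boundary estimates]\label{prop:half}
For every $\ell$ there are $k,\rho_0,C$ with the following property. Let $|e|=1$ and $F\in C^k(\overline B_{1/2})$. Let $w\in C(\overline B_{1/2})$ satisfy
\[
w=0\ \mbox{ in }\{y_e\le0\},\qquad Lw=F\ \mbox{ in }B_{1/2}\cap\{y_e>0\}.
\]
Then
\[
\|w\|_{C^\ell(\overline B_{\rho_0}\cap\{y_e\ge0\})}\le C\,\big(\|w\|_{L^\infty(B_{1/2})}+\|F\|_{C^k(B_{1/2})}\big).
\]
\end{prop}
\begin{proof}
The operator $L$ is unchanged by an orthogonal change of the frame $Y_1,\dots,Y_m$, so we may take $y_e=y_1$. We normalize the bracket on the right-hand side to $1$.

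The hyperplane $\mathbb W=\{y_1=0\}$ is a subgroup, and left translations by $\mathbb W$ preserve $y_1$. Let $Z\in\mathbb W$ with $|Z|\le1$. Then $\delta_{\tau Z}w$ vanishes in $\{y_1\le0\}$, and $|L\delta_{\tau Z}w|\le C\tau$ in $\{y_1>0\}$. For $\eps>0$, the functions $(\pm\delta_{\tau Z}w-\eps)_+$ vanish near $\{y_1\le0\}$. Applying \eqref{kato} and letting $\eps\to0$, we get
\[
L(\delta_{\tau Z}w)_\pm\ge-C\tau
\]
across the hyperplane as well.

By Proposition \ref{prop:scheme}, the quotients $\delta_{\tau Z}w/\tau$ are locally bounded. By Proposition \ref{prop:linear} and Lemma \ref{lm:barrier}, they are locally equicontinuous. Hence, in a slightly smaller ball, $\widehat Zw$ satisfies the same assumptions as $w$, with right-hand side $\widehat ZF$. We can repeat the argument $k$ times.

Now use the coordinates $(h,y_1)\in\mathbb W\times\R$ given by $g=h\,(y_1Y_1)$. The fields $\widehat Z$ above form a frame on each level set of $y_1$. So all the derivatives of $w$ with respect to $h$, up to order $k$, are bounded near $0$. In these coordinates $Y_1=\partial_{y_1}$, while the other $Y_i$ annihilate $y_1$. The equation thus reads
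\[
\partial^2_{y_1}w=F-\mathcal Tw,
\]
where $\mathcal T$ has smooth coefficients and contains only derivatives in $h$, of order at most two. This bounds $\partial_{y_1}^2\partial_h^\beta w$ for $|\beta|\le k-2$, and then $\partial_{y_1}\partial_h^\beta w$ by interpolation in $y_1$. Differentiating the equation in $y_1$ and arguing by induction, we bound all the derivatives of order up to $\ell+1$, provided $k$ is large.
\end{proof}

\section{Proof of Theorem \ref{teo:main}}\label{sec:main}

\subsection{Improvement of flatness of any order}
Fix an integer $d\ge1$, and let $k\ge d$ be given by Proposition \ref{prop:half} with $\ell=d+2$. We approximate $u_{x,r}$ by functions $\frac12\phi_+^2$ with $\phi\in\mathcal P_d$. These are not exact solutions, so their error in the equation is included in the excess:
\[
\mathcal R_{x,r}(\phi)=L_{x,r}\Big(\frac{\phi^2}2\Big)-f_{x,r},
\]
\[
\mathcal E(x,r,\phi)=\Big\|u_{x,r}-\frac12\phi_+^2\Big\|_{L^\infty(B_1)}+\|\mathcal R_{x,r}(\phi)\|_{C^{k+1}(B_1)}.
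\]
We write $\phi^{[\rho]}=\rho^{-1}\phi\circ D_\rho$. Then $\mathcal R_{x,\rho r}(\phi^{[\rho]})=\mathcal R_{x,r}(\phi)\circ D_\rho$.

\begin{lm}[One step]\label{lm:step}
There are $\rho\in(0,1/2)$ and $C_0,\eps_0>0$ with the following property. Let $x\in\K$, $|e|=1$ and $\phi\in\mathcal P_d$. Suppose that
\[
r\le\eps_0,\qquad\|\phi-y_e\|_{L^\infty(B_1)}\le\eps_0,\qquad\mathcal E(x,r,\phi)\le\eps,\qquad 0<\eps\le\eps_0.
\]
Then there is $q\in\mathcal P_d$ with $\|q\|_{L^\infty(B_1)}\le C_0$ such that
\[
\mathcal E\big(x,\rho r,(\phi+\eps q)^{[\rho]}\big)\le\rho^{d-1/2}\,\eps.
\]
\end{lm}
\begin{proof}
The constants $\rho$ and $C_0$ will be chosen below, independently of the sequences which follow. If no $\eps_0$ works, there are counterexamples $x_j,r_j,\phi_j,\eps_j$ with $r_j,\eps_j\to0$ and $\phi_j\to y_e$, for some unit vector $e$. We abbreviate $U_j=u_{x_j,r_j}$, and similarly $L_j$, $f_j$, $\mathcal R_j$. Set
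\[
w_j=\frac{U_j-\frac12(\phi_j)_+^2}{\eps_j},\qquad F_j=\frac{\mathcal R_j(\phi_j)}{\eps_j}.
\]
Then $|w_j|\le1$ in $B_1$ and, up to a subsequence, $F_j\to F$ in $C^k(\overline B_1)$.

\smallskip
\noindent{\bf Compactness.} Since $(\phi_j)_+^2\in C^{1,1}$, we have
\[
\eps_j\,L_jw_j=f_j\,1_{\{U_j>0\}}-(f_j+\eps_jF_j)\,1_{\{\phi_j>0\}}.
\]
Where $w_j>0$ we have $U_j>0$, hence $L_jw_j\ge-1$. Where $w_j<0$ we have $\phi_j>0$, hence $L_jw_j\le1$.

Moreover, $U_j\to\frac12(y_e)_+^2$ uniformly in $B_1$. By Lemma \ref{lm:nondeg}, there are $s_j\to0$ such that $w_j=0$ in $B_{3/4}\cap\{y_e\le-s_j\}$. Lemma \ref{lm:barrier} then gives
\[
|w_j|\le C\,(y_e+s_j)_+\qquad\mbox{in }B_{2/3}.
\]
On each compact subset of $B_1\cap\{y_e>0\}$ we have $L_jw_j=-F_j$ for large $j$, and Proposition \ref{prop:linear} applies. So a subsequence of $w_j$ converges uniformly on $\overline B_{1/2}$ to a function $w$ with
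\[
w=0\ \mbox{ in }\{y_e\le0\},\qquad Lw=-F\ \mbox{ in }\{y_e>0\}.
\]

\noindent{\bf The correction.} By Proposition \ref{prop:half}, $w$ is of class $C^{d+2}$ on $\overline B_{\rho_0}\cap\{y_e\ge0\}$, with a bound independent of the sequences. Its Taylor polynomial $\mathrm T_{d+1}w$ vanishes on the dilation invariant hyperplane $\{y_e=0\}$. Thus
\[
\mathrm T_{d+1}w=y_e\,q,\qquad q\in\mathcal P_d,\quad\|q\|_{L^\infty(B_1)}\le C_0,
\]
which fixes $C_0$. By \eqref{taylor} and the homogeneity of $L$, for $\rho\le\rho_0$ we have
\[
\|w-(y_e)_+\,q\|_{L^\infty(B_\rho)}\le C\rho^{d+2},\qquad L(y_e\,q)=-\mathrm T_{d-1}F.
\]
Let $\phi_j'=\phi_j+\eps_jq$. As $j\to\infty$,
\[
\frac{U_j-\frac12(\phi_j')_+^2}{\eps_j}=w_j-(\phi_j)_+\,q+O(\eps_j)\to w-(y_e)_+\,q\qquad\mbox{uniformly in }B_{1/2},
\]
and
\[
\frac{\mathcal R_j(\phi_j')}{\eps_j}=F_j+L_j(\phi_j\,q)+O(\eps_j)=F_j-\mathrm T_{d-1}F_j+o(1)\qquad\mbox{in }C^{k+1}(B_1).
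\]
Rescaling and using \eqref{taylor} once more, we obtain
\[
\limsup_{j\to\infty}\frac{\mathcal E\big(x_j,\rho r_j,(\phi_j')^{[\rho]}\big)}{\eps_j}\le C\rho^d,
\]
with $C$ independent of $\rho$ and of the sequences. Choosing $\rho$ so that $C\rho^d<\rho^{d-1/2}$, we reach a contradiction.
\end{proof}

\begin{prop}[Expansion]\label{prop:expansion}
For every $d\ge1$ there are $\eps_1,C>0$ with the following property. Let $x\in\F\cap\K$ and $|e|=1$, and suppose that
\begin{equation}\label{flat}
\eps:=r+\Big\|u_{x,r}-\frac12(y_e)_+^2\Big\|_{L^\infty(B_1)}<\eps_1.
\end{equation}
Then there is $\psi\in\mathcal P_d$ with $\psi(0)=0$, $\|\psi-y_e\|_{C^1(B_1)}\le1/2$ and
\begin{equation}\label{expansion}
\Big|u_{x,r}(g)-\frac12\psi(g)_+^2\Big|\le C\,\|g\|^{d+3/2}\qquad\mbox{in }B_1.
\end{equation}
\end{prop}
\begin{proof}
Let $\phi_0=y_e$. Since $\mathcal R_{x,r}(y_e)=O(r)$, we have $\mathcal E(x,r,\phi_0)\le C_1\eps$. Set $\lambda_i=C_1\,\eps\,\rho^{i(d-1/2)}$. We wish to apply Lemma \ref{lm:step} repeatedly, so as to get
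\begin{equation}\label{iter}
\mathcal E(x,\rho^ir,\phi_i)\le\lambda_i,\qquad\phi_{i+1}=(\phi_i+\lambda_i\,q_i)^{[\rho]}.
\end{equation}
Suppose that $\phi_0,\dots,\phi_i$ have been constructed. We must check that $\phi_i$ is still close to $y_e$.

Define $\psi_j$ by $\phi_j=\psi_j^{[\rho^j]}$. For $j<i$, the coefficients of degree $a\le d$ of $\psi_{j+1}-\psi_j$ are bounded by
\begin{equation}\label{coeff}
C\,\lambda_j\,\rho^{j(1-a)}\le C\,\eps\,\rho^{j(d+1/2-a)}.
\end{equation}
This is summable in $j$, so all the coefficients of $\psi_i-y_e$ are at most $C\eps$. The same then holds for the coefficients of positive degree of $\phi_i-y_e$. In particular $|\nabla\phi_i|\le2$ in $B_1$.

The constant term is controlled by using $x\in\F$. From $u(x)=0$ and \eqref{iter} we get $\phi_i(0)\le\sqrt{2\lambda_i}$. If $\phi_i(0)=-s<0$, then $u_{x,\rho^ir}\le\lambda_i$ for $|g|\le\frac12\min\{s,1\}$, and Lemma \ref{lm:nondeg} gives $s\le C\sqrt{\lambda_i}$. Hence $\|\phi_i-y_e\|_{L^\infty(B_1)}\le C\sqrt\eps$, with $C$ independent of $i$. If $\eps_1$ is small, the iteration never stops.

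By \eqref{coeff}, the polynomials $\psi_i$ converge to some $\psi$ within $C\eps$ of $y_e$, and $\psi(0)=\lim\rho^i\phi_i(0)=0$. In $B_{\rho^i}$ we have
\[
|\psi-\psi_i|\le C\rho^{i(d+1/2)},\qquad|\psi|+|\psi_i|\le C\rho^i,\qquad
\Big|u_{x,r}-\frac12(\psi_i)_+^2\Big|\le\rho^{2i}\lambda_i.
\]
These estimates give \eqref{expansion}.
\end{proof}

\subsection{The dichotomy}
Let us call $x\in\F$ \emph{flat} if $u_{x,r}\to\frac12(y_e)_+^2$ as $r\to0$, for some unit vector $e$. A point satisfying \eqref{flat} is flat. Indeed, \eqref{expansion} gives convergence to $\frac12(y_{e'})_+^2$, where $y_{e'}\ne0$ is the part of degree one of $\psi$. This limit is a model solution, which forces $|e'|=1$.

\begin{lm}\label{lm:nonflat}
Let $x_j\in\F\cap\K$ be points which are not flat, and let $r_j\to0$. If $u_{x_j,r_j}\to v$ locally uniformly, then $v$ has the form \eqref{poly}.
\end{lm}
\begin{proof}
By Lemma \ref{lm:growth} and Theorem \ref{teo:liouville}, we have $v=V\circ\pi$ with $V$ as in Proposition \ref{prop:euclid}. Suppose that \eqref{poly} fails. Then for some $\rho$, the function $\rho^{-2}v\circ D_\rho$ is within $\eps_1/2$ of $\frac12(y_e)_+^2$ in $B_1$, where $\eps_1$ corresponds to $d=1$. So for large $j$ the point $x_j$ satisfies \eqref{flat} at the scale $\rho\,r_j$, and it is flat.
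\end{proof}

If $x_0$ is not flat, every blow-up at $x_0$ has the form \eqref{poly}. In particular it is positive a.e. in $B_1^+$, so $\theta(x_0,r)\to0$. If $x_0$ is flat, Lemma \ref{lm:nondeg} shows that $u_{x_0,r}$ eventually vanishes on each compact subset of $B_1\cap\{y_e<0\}$, so $\theta(x_0,r)\to1/2$.

Thus flat points and regular points coincide. Only the description of $\F$ near a flat point remains to be proved.

\subsection{Smoothness of the free boundary}
Let $x_0$ be flat, and take for $\K$ a compact neighborhood of $x_0$. Fix $\ell\ge1$ and set $d=2\kappa(\ell+1)$. Choose $r$ and $e$ so that \eqref{flat} holds at $x_0$. From now on $r$ is fixed, and constants may depend on it.

By continuity, \eqref{flat} holds at every $x\in\F$ close to $x_0$. All these points are therefore regular, and we have polynomials $\psi_x$ such that
\begin{equation}\label{eucl}
\Big|u_{x,r}(g)-\frac12\psi_x(g)_+^2\Big|\le C\,|g|^{2\ell+2}\qquad\mbox{in }B_1.
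\end{equation}
The submersion $\Phi_x\circ D_r$ has a local right inverse $S_x$ with $S_x(x)=0$, depending smoothly on $x$. The functions
\[
p_x=r\sqrt{f(x)}\;\psi_x\circ S_x
\]
are defined in a fixed neighborhood of $x_0$, where they are bounded in $C^\infty$. They satisfy $p_x(x)=0$ and, by \eqref{eucl},
\begin{equation}\label{sqrt}
\big|\sqrt{2u(\xi)}-p_x(\xi)_+\big|\le C\,|\xi-x|^{\ell+1}.
\end{equation}

\noindent{\bf Transversality.} Comparing \eqref{eucl} with \eqref{sqrt} at $\xi=\Phi_x(D_rg)$, we get
\[
p_x(\Phi_x(D_rg))_+=r\sqrt{f(x)}\;\psi_x(g)_++O(|g|^2).
\]
Two linear forms with the same positive part coincide. Hence $X_ip_x(x)=\sqrt{f(x)}\,\partial_{y_i}\psi_x(0)$ for $1\le i\le m$, and
\begin{equation}\label{transv}
\sum_{i=1}^me_i\,X_ip_x(x)\ge\frac12\sqrt{f(x)}.
\end{equation}
We choose linear coordinates $\xi=(\xi',\xi_N)$ in which $\sum e_iX_i(x_0)=\partial_N$. Then $\partial_Np_x\ge c>0$ in a fixed neighborhood of $x_0$, for all $x\in\F$ close to $x_0$.

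\smallskip
\noindent{\bf Location of $\F$.} By \eqref{sqrt},
\begin{equation}\label{above}
u(\xi)=0\qquad\Longrightarrow\qquad p_x(\xi)\le C\,|\xi-x|^{\ell+1}.
\end{equation}
We also have
\begin{equation}\label{below}
\xi\in\overline{\{u>0\}}\qquad\Longrightarrow\qquad p_x(\xi)\ge-C\,|\xi-x|^{\ell+1}.
\end{equation}
Indeed, let $p_x(\xi)=-a<0$. Then $a\le C|\xi-x|$, and $p_x\le0$ in the ball of center $\xi$ and radius $a/C$. In this ball $u\le C|\xi-x|^{2\ell+2}$ by \eqref{sqrt}. Lemma \ref{lm:nondeg} gives $a^2\le C|\xi-x|^{2\ell+2}$, which is \eqref{below}.

Therefore $|p_x(\xi)|\le C|\xi-x|^{\ell+1}$ for all $x,\xi\in\F$ close to $x_0$. In particular, near $x_0$ each vertical line meets $\F$ at most once. Next we use \eqref{above} and \eqref{below} with $x=x_0$. For small $s>0$, they show that $u>0$ near $x_0+(0,s)$ and $u=0$ near $x_0-(0,s)$. So each nearby vertical segment does meet $\F$. We conclude that, locally,
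\[
\F=\{\xi_N=\gamma(\xi')\},\qquad\{u>0\}=\{\xi_N>\gamma(\xi')\}.
\]

\noindent{\bf Conclusion.} By the implicit function theorem, the zero set of $p_x$ is the graph of a function $\gamma_x$, and these functions are bounded in $C^\infty$. We have
\[
|\gamma(\xi')-\gamma_x(\xi')|\le C\,|\xi'-x'|^{\ell+1}.
\]
Thus $\gamma$ is approximated at every point, uniformly, by a polynomial of degree $\ell$ with an error of order $\ell+1$. By the converse of Taylor's theorem \cite{Cam}, $\gamma\in C^\ell$ near $x_0'$. The tangent hyperplane at $x$ is the kernel of $dp_x(x)$, so $\F$ is non-characteristic by \eqref{transv}.

The neighborhood obtained depends on $\ell$. However, the set of regular points is relatively open, and the argument applies for every $\ell$ at each of its points. Hence this set is a $C^\infty$ hypersurface. Theorem \ref{teo:main} is proved.\qed

\section{Proof of Theorem \ref{teo:sing}}\label{sec:sing}

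In this section there is no drift, so $g=(y,z)$ and $L$ is formally self-adjoint. For $x\in\F\cap\K$ and small $r$, we set
\[
r_i=2^{-i}r,\qquad U_i=u_{x,r_i},\qquad\chi_i=1_{\{U_i=0\}},\qquad i\ge0.
\]
For a test function $\psi$ on $\G$ we write
\[
\overline\psi(y)=\int\psi(y,z)\,dz,\qquad\psi^\sharp=2^Q\,\psi\circ D_2.
\]
By duality, $\overline{L\psi}=\Delta\overline\psi$ and $\overline{\widehat Y_a\psi}=\partial_{y_a}\overline\psi$. Also, $\int\psi\,(w\circ D_{1/2})=\int\psi^\sharp\,w$. From \eqref{rescaled} and Lemma \ref{lm:growth},
\begin{equation}\label{weak}
\Big|\int U_i\,L\psi-\int(1-\chi_i)\,\psi\Big|\le C\,r_i\,\|\psi\|_{W^{2,1}},\qquad\psi\in C_0^\infty(B_R).
\end{equation}

\subsection{Comparison with a model solution}

\begin{lm}\label{lm:compare}
There is $\gamma>0$ such that, for $x\in\F\cap\K$ and small $r$, we can find a model solution $v_{x,r}$ in $B_2$ with
\[
\|u_{x,r}-v_{x,r}\|_{L^\infty(B_2)}\le C\,r^\gamma.
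\]
\end{lm}
\begin{proof}
The function $U=u_{x,r}$ is bounded in $C^{0,\alpha}(B_3)$. Let $W$ be its regularization \eqref{moll}, with $\eps=r^{1/(2+\alpha)}$. In $B_2$ we have $|W(g)-U(h\,g)|\le C\eps^\alpha$ for $|h|\le\eps$. By \eqref{weak}, $LW$ differs from the regularization of $1_{\{U>0\}}$ by at most $Cr\eps^{-2}$. Thus, with $\gamma=\alpha/(2+\alpha)$ and $\lambda=Cr^\gamma$,
\[
W\ge0,\qquad|W-U|\le\lambda,\qquad-\lambda\le LW\le1+\lambda,\qquad LW\ge1-\lambda\ \mbox{ in }\{W>\lambda\}.
\]
For $0<s\le\lambda$, let $\beta_s(a)=\min\{1,a_+/s\}$. Minimizing the associated convex energy, we find a weak solution $v_s$ of $Lv_s=\beta_s(v_s)$ in $B_2$, with boundary datum $W$.

Let $\zeta=5-y_1^2$, so that $1\le\zeta\le5$ in $B_2$ and $L\zeta=-2$. Then $W+\lambda\zeta$ is a supersolution, while $W-\lambda\zeta$ and $0$ are subsolutions. By weak comparison, $v_s\ge0$ and $|v_s-W|\le5\lambda$. By Proposition \ref{prop:linear}, $v_s$ converges locally uniformly along a sequence $s\to0$. The limit is the required model solution.
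\end{proof}

\subsection{Summability of the vertical errors}
Since $Y_1,\dots,Y_m$ now generate $\mathfrak g$, we have $\Gamma>0$ in $\G\setminus\{0\}$. Fix $a_0$ so large that $\{\Gamma\ge a_0\}\subset B_{1/2}$. Let $\beta$ be smooth, concave and nondecreasing, with $\beta(a)=a$ for $a\le a_0$ and $\beta$ constant for $a\ge2a_0$. We set
\[
H=-L\big(\beta(\Gamma)\big),\qquad
\Theta=\frac14\,\beta(\Gamma)^\sharp-\beta(\Gamma)=2^{Q-2}\beta(2^{2-Q}\,\Gamma)-\beta(\Gamma).
\]
Both functions belong to $C_0^\infty(B_1)$, and they are nonnegative by concavity. Moreover,
\begin{equation}\label{mean}
\Theta(0)>0,\qquad\int H=1,\qquad L\Theta=H-H^\sharp.
\end{equation}

The next lemma says that, up to summable errors, the contact set behaves as if it did not depend on $z$.

\begin{lm}\label{lm:vertical}
Let $\psi\in C_0^\infty(\G)$ with $\overline\psi\equiv0$. Then
\[
\lim_{r\to0}\ \sup_{x\in\F\cap\K}\ \sum_{i=0}^\infty\Big|\int\psi\,\chi_i\Big|=0.
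\]
\end{lm}
\begin{proof}
Let $v_i=v_{x,r_i}$, and let $Z=Z_j$ with $j>m$. The weight of $Z$ is at least $2$, so the model solution $v_i'=4\,v_i\circ D_{1/2}$ satisfies $|\widehat Zv_i'|\le|\widehat Zv_i|\circ D_{1/2}$. By Lemma \ref{lm:compare}, we also have $|v_i'-v_{i+1}|\le Cr_i^\gamma$ in $B_2$. Set
\[
M_i=\int H\,|\widehat Zv_i|,\qquad\gamma'=\frac{\gamma\,\sigma}{1+\sigma}.
\]
From \eqref{stable} we get $M_{i+1}\le\int H^\sharp|\widehat Zv_i|+Cr_i^{\gamma'}$. By \eqref{der}, $L\widehat Zv_i$ is a measure with $|L\widehat Zv_i|\le L|\widehat Zv_i|$. Hence \eqref{mean} gives
\[
\int\Theta\,d|L\widehat Zv_i|\le\int(H-H^\sharp)\,|\widehat Zv_i|\le M_i-M_{i+1}+C\,r_i^{\gamma'}.
\]
The sum telescopes:
\begin{equation}\label{telescope}
\sum_{i=0}^\infty\int\Theta\,d|L\widehat Zv_i|\le M_0+C\,r^{\gamma'}.
\end{equation}
Furthermore, $M_0\to0$ as $r\to0$, uniformly in $x$. Indeed, by Lemmas \ref{lm:growth} and \ref{lm:compare} and Theorem \ref{teo:liouville}, any sequence $v_{x,r}$ with $r\to0$ has a subsequence converging uniformly in $B_2$ to a model solution independent of $z$. We then use \eqref{stable}.

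We turn to $\psi$. The sum in the statement is unchanged if $(\psi,r)$ is replaced by $(\psi^\sharp,2r)$. So we may assume that $\psi$ is supported in a small cube on which $\Theta\ge c>0$. As $\overline\psi=0$, the function $\psi$ is the divergence of a smooth vector field supported in the same cube, and having only $z$-components. The fields $\widehat Z_j$ with $j>m$ are divergence free, and they span the $z$-directions at every point. Therefore
\[
\psi=\sum_{j>m}\widehat Z_j\psi_j,\qquad\psi_j\in C_0^\infty(\G),\quad|\psi_j|\le C\,\Theta.
\]
Using $\int\psi=0$, \eqref{weak} and Lemma \ref{lm:compare}, we obtain
\[
\Big|\int\psi\,\chi_i\Big|\le\Big|\int v_i\,L\psi\Big|+C\,r_i^\gamma
\le C\sum_{j>m}\int\Theta\,d|L\widehat Z_jv_i|+C\,r_i^\gamma.
\]
The conclusion follows from \eqref{telescope}.
\end{proof}

\subsection{The quadratic part}
We first modify $H$ so as to prescribe $\overline H$. Since $\mathfrak g$ is free, each orthogonal map of $\R^m$ extends to a graded automorphism of $\G$. This automorphism preserves $L$ and the measure, hence $\Gamma$ and $H$. So $\overline H$ is radial.

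Fix a radial nonincreasing $\varrho\in C_0^\infty(\R^m)$, constant near $0$ and with integral $1$. Fix also a test function $\eta(z)\ge0$ with integral $1$ and $\eta(0)>0$. The function $\overline H-\varrho$ is radial with zero integral, so it equals $\Delta b$ for some $b\in C_0^\infty(\R^m)$. The test functions
\[
H_1=H-L(b\,\eta),\qquad\Theta_1=\Theta-b\,\eta+\frac14\,(b\,\eta)^\sharp
\]
satisfy $\overline H_1=\varrho$ and $L\Theta_1=H_1-H_1^\sharp$.

In particular $\Delta\overline\Theta_1=\varrho-2^m\varrho(2\,\cdot)$. Thus $\overline\Theta_1$ is a function of $s=|y|$, and
\[
\frac{\overline\Theta_1'(s)}{s}=-\int_1^2\varrho(s\tau)\,\tau^{m-1}\,d\tau.
\]
Differentiating once more, we find that the trace-free part of the Hessian of $\overline\Theta_1$ is
\begin{equation}\label{hess}
a(y)\,\Big(y\otimes y-\frac{|y|^2}m\,I\Big),\qquad
a(y)=\frac{\zeta(y)-\zeta(2y)}{|y|^{m+2}},\qquad
\zeta(y)=-\int_{|y|}^\infty\varrho'(\tau)\,\tau^m\,d\tau.
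\end{equation}
Here $\zeta\ge0$ is a test function, equal to a positive constant near $0$. The function $a$ is nonnegative and compactly supported in $\R^m\setminus\{0\}$.

Let $\mathcal D\psi$ denote the trace-free symmetric part of the matrix $(\widehat Y_j\widehat Y_k\psi)_{1\le j,k\le m}$. The operator $\mathcal D$ commutes with $L$, and $\mathcal D(\psi^\sharp)=4(\mathcal D\psi)^\sharp$. We define
\[
A_i=\frac Im+\int U_i\,\mathcal DH_1 .
\]
These matrices are symmetric and bounded, with trace $1$. If $U_i$ is replaced by $P_B$ with $B\in\mathcal M$, an integration by parts shows that the formula returns $B$.

Since $U_{i+1}=4\,U_i\circ D_{1/2}$ and $\int\mathcal D\Theta_1=0$, estimate \eqref{weak} gives
\[
A_{i+1}-A_i=\int U_i\,\mathcal D(H_1^\sharp-H_1)=-\int U_i\,L\mathcal D\Theta_1=\int\chi_i\,\mathcal D\Theta_1+O(r_i).
\]
The integral of $\mathcal D\Theta_1$ with respect to $z$ is the matrix in \eqref{hess}. So Lemma \ref{lm:vertical} yields
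\begin{equation}\label{increment}
A_{i+1}-A_i=\int\chi_i\,a(y)\,\eta(z)\,\Big(y\otimes y-\frac{|y|^2}m\,I\Big)+E_i,\qquad\sum_{i=0}^\infty|E_i|\le\omega(r).
\end{equation}
From now on $x\in\Sigma\cap\K$, and $\omega(r)$ denotes any quantity tending to $0$ with $r$, uniformly in $x$ and $i$. Matrices carry the Hilbert--Schmidt norm.

\subsection{Uniqueness and continuity of the blow-up}
By Lemma \ref{lm:nonflat}, every limit of rescalings at points of $\Sigma\cap\K$, with scales tending to $0$, is a form $P_B$ with $B\in\mathcal M$. By compactness, for every fixed $R$,
\begin{equation}\label{close}
\operatorname{dist}(A_i,\mathcal M)+|A_{i+1}-A_i|+\|U_i-P_{A_i}\|_{L^\infty(B_R)}\le\omega(r).
\end{equation}
Set $\mu_i=\int\chi_i\,a\,\eta$ and let $B\in\mathcal M$. We take the scalar product of \eqref{increment} with the trace-free matrix $A_{i+1}+A_i-2B$. Where $\chi_i\,a\,\eta\ne0$ we have $U_i=0$, so $\langle(A_{i+1}+A_i)y,y\rangle\le\omega(r)$ by \eqref{close}. Therefore
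\begin{equation}\label{monneau}
|A_{i+1}-B|^2-|A_i-B|^2\le\omega(r)\,\mu_i-2\int\chi_i\,a\,\eta\,\langle B\,y,y\rangle+C\,|E_i|.
\end{equation}

We first choose $B=I/m$. Since $|y|$ is bounded from below on the support of $a$, for small $r$ the right-hand side is at most $-c\,\mu_i+C|E_i|$. Summing over $i$, we get
\begin{equation}\label{summable}
\sum_{i=0}^\infty\mu_i\le C.
\end{equation}
By \eqref{increment}, the sequence $A_i$ converges. By \eqref{close}, its limit $A(x)$ belongs to $\mathcal M$ and $U_i\to P_{A(x)}$. As $P_{A(x)}$ is homogeneous, $u_{x,s}\to P_{A(x)}$ as $s\to0$ without restriction to dyadic scales. In particular $A(x)$ does not depend on $r$.

Next we choose for $B$ the element of $\mathcal M$ nearest to $A_0$. We drop the nonpositive term in \eqref{monneau}, sum over $i$ and use \eqref{summable}. This gives
\[
|A(x)-B|^2\le|A_0-B|^2+\omega(r).
\]
Together with \eqref{close} for $i=0$, it proves \eqref{unique}. Finally, for fixed $r$ the map $x\mapsto u_{x,r}$ is continuous with values in $L^\infty(B_1)$. So $x\mapsto P_{A(x)}$ is a uniform limit of continuous maps on $\Sigma\cap\K$, and $A$ is continuous.

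\subsection{The Dini condition}
Let $\nu_i=\int\chi_i\,\zeta\,\eta$, with $\zeta$ as in \eqref{hess}. We have $\zeta(y)\le\zeta(2y)+C\,a(y)$. The functions $\zeta(2y)\,\eta(z)$ and $2^{-m}(\zeta\eta)^\sharp$ have the same integral with respect to $z$, and $\int\chi_i\,(\zeta\eta)^\sharp=\nu_{i+1}$. Thus Lemma \ref{lm:vertical} gives
\[
\nu_i\le2^{-m}\,\nu_{i+1}+C\,\mu_i+E_i',\qquad\sum_{i=0}^\infty|E_i'|\le C.
\]
The $\nu_i$ are bounded. Taking partial sums and using \eqref{summable}, we obtain $\sum\nu_i\le C$.

Since $\zeta\eta\ge c>0$ in some ball $B_s$, we have $\theta(x,\rho)\le C\nu_i$ for $s\,r_{i+1}\le\rho\le s\,r_i$. This proves \eqref{dini}, and with it Theorem \ref{teo:sing}.\qed

\appendix

\section{Proof of Proposition \ref{prop:linear}}\label{sec:A}

We rely on the subelliptic estimates of \cite{Ho,Ko}. There is $\varsigma>0$ such that, for $\mathcal O'\Subset\mathcal O''\Subset\mathcal O$ and $s\ge0$,
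\begin{equation}\label{kohn}
\|w\|_{H^{s+\varsigma}(\mathcal O')}\le C\,\big(\|\widetilde Lw\|_{H^s(\mathcal O'')}+\|w\|_{L^2(\mathcal O'')}\big),
\end{equation}
whenever the right-hand side is finite. The constants are uniform over families of vector fields which are bounded in $C^\infty$ and satisfy H\"ormander's condition uniformly, see \cite[Chapter 5]{BB}. This is our situation for small $r$.

\begin{proof}
We may assume $|w|\le1$ and $|\widetilde Lw|\le1$. Let $\lambda\ge1$. For every $F\in L^\infty(\mathcal O)$ there is a function $F'$ such that
\[
(\lambda-\widetilde L)\,F'=\lambda\,F\ \mbox{ in }\mathcal O,\qquad\|F'\|_{L^\infty}\le\|F\|_{L^\infty},\qquad F'\ge0\ \mbox{ if }F\ge0.
\]
To see this, extend $F$ by zero and solve the homogeneous Dirichlet problem in $B_R$, with $\widetilde L+\eps\Delta$ in place of $\widetilde L$. Then take a weak$^*$ limit as $\eps\to0$.

Fix an integer $J$ with $J\varsigma>2+n/2$. Set $F_0=\widetilde Lw$, $F_i=F_{i-1}'$ and
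\[
w_\lambda=w+\frac1\lambda\,(F_1+\dots+F_J).
\]
We have $\widetilde LF_i=\lambda(F_i-F_{i-1})$. Hence $\widetilde Lw_\lambda=F_J$, and $|w_\lambda-w|\le J/\lambda$. By \eqref{kohn} and induction on $j\le i$, the function $F_i$ is bounded in $H^{j\varsigma}_{loc}$ by $C\lambda^j$. One more use of \eqref{kohn}, with Sobolev's embedding, gives
\[
w_\lambda\in C^2(\mathcal O),\qquad\|w_\lambda\|_{C^2(\mathcal O')}\le C\lambda^J.
\]
So, locally, $|w(g)-w(g')|\le2J/\lambda+C\lambda^J|g-g'|$. Optimizing in $\lambda$, we get {\it i)} with $\alpha=1/(J+1)$.

If $\widetilde Lw\ge0$, then $\widetilde Lw_\lambda\ge0$ in the classical sense. For small $r$ we have $\widetilde L(y_1^2)\ge1$ in $B_R$. Thus $w_\lambda+\eps y_1^2$ has no interior maximum point. Letting $\eps\to0$ and $\lambda\to\infty$, we get {\it ii)}.
\end{proof}

\section{Barriers}

\begin{lm}[Nondegeneracy]\label{lm:nondeg}
There is $c>0$ with the following property. Let $U=u_{x,r}$ with $x\in\K$ and $r$ small. If $g_0\in\overline{\{U>0\}}$ and $\{|g-g_0|\le s\}\subset B_1$, then
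\[
\max_{|g-g_0|\le s}U\ge c\,s^2.
\]
The same holds for $u$, on Euclidean balls contained in $\K$.
\end{lm}
\begin{proof}
By continuity we may assume $U(g_0)>0$. By hypoellipticity, $U$ is smooth in $\{U>0\}$. For a small $c$, the function $U-c\,|g-g_0|^2$ is a strict subsolution of $L_{x,r}$ there. Its maximum on the closed ball is positive, so it is attained in $\{U>0\}$, and therefore on the sphere. The proof for $u$ is identical.
\end{proof}

\begin{lm}[Decay at a hyperplane]\label{lm:barrier}
Let $0<\rho<R\le1$, $|e|=1$ and $s\ge0$. Let $\widetilde L=L_{x,r}$ with $r\ge0$ small. Let $w\in C(B_R)$ satisfy $|w|\le1$, and $w=0$ in $\{y_e\le-s\}$. Suppose that, in the open set $\{w\ne0\}$, the function $\widetilde Lw$ is bounded and $\operatorname{sign}(w)\,\widetilde Lw\ge-1$. Then
\[
|w|\le C\,(y_e+s)_+\qquad\mbox{in }B_\rho,
\]
with $C$ independent of $w$, $e$ and $s$.
\end{lm}
\begin{proof}
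Let $3a$ be the Euclidean distance from $B_\rho$ to $\partial B_R$. It is enough to consider a point $g_1\in B_\rho$ with $0<y_e(g_1)+s<a$. Let $g_0$ be its orthogonal projection on $\{y_e=-s\}$, and set
\[
\Psi(g)=\frac{|g-g_0|^2}{a^2}+M\,\big(1-\exp(-y_e-s)\big).
\]
We have $\widetilde Ly_e=O(r)$ and $\sum_{i=1}^m(\widetilde Y_iy_e)^2=1+O(r)$. Hence, for a large constant $M$, we get $\widetilde L\Psi\le-1$ in $\{|g-g_0|<a\}$.

On the boundary of $\{w>0\}\cap\{|g-g_0|<a\}$ we have $w\le\Psi$. By Proposition \ref{prop:linear} {\it ii)}, the same holds inside. Thus
\[
w(g_1)\le\Psi(g_1)\le C\,(y_e(g_1)+s).
\]
The same argument applies to $-w$.
\end{proof}

\end{document}
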